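\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\bsa}{\boldsymbol{a}}
\newcommand{\bsb}{\boldsymbol{b}}
\newcommand{\bsh}{\boldsymbol{h}}
\newcommand{\bsw}{\boldsymbol{w}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsy}{\boldsymbol{y}}
\newcommand{\bsz}{\boldsymbol{z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\mathrm{e}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\MA}{\operatorname{MA}}

\allowdisplaybreaks

\begin{document}

\title{Approximation of analytic functions\\ from random points}
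\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the recovery of analytic functions of $s$ variables from their values at
independent random points. The benchmark is the minimal worst-case error of
algorithms that use arbitrary linear functionals. This error decays exponentially,
and we ask for the exact constant in the exponent. For every fixed $s$, the
following statements hold almost surely.
\begin{itemize}
\item In weighted Korobov spaces of analytic periodic functions, uniformly
distributed points attain this constant. The number of random points needed for
error $\e$, divided by the minimal number of linear functionals, tends to one.
\item Let $K\subset\CC^s$ be a compact set with a H\"older continuous extremal
function, for instance a real cube, ball or simplex, and draw the points from its
equilibrium measure. Then Lagrange interpolation of degree $k$ at the first
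$\binom{k+s}{s}$ points has Lebesgue constant $\de^{o(k)}$. It therefore converges
for analytic functions at the best possible geometric rate, without a single
spare point.
\item For every other distribution on $K$ with a H\"older continuous potential the
Lebesgue constants grow exponentially. The exact rate is determined by the
solution of a complex Monge--Amp\`ere equation.
\end{itemize}
For random nodes, this extends the univariate theory of Runge, Fej\'er, Kalm\'ar
and Walsh to any number of variables.
\end{abstract}

\section{Introduction}

We study approximation of analytic functions of $s$ variables by algorithms that
use function values at independent random points. The points are drawn once, and
the error is then measured in the worst case over a class of functions. For
analytic functions the minimal errors decay exponentially, so a constant factor in
the number of points changes the error by a power. We therefore ask whether random
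points can be optimal with a factor that tends to one.

Dick, Kritzer, Pillichshammer and Wo\'zniakowski~\cite{DKPW} considered
$L_2$-approximation in Korobov spaces of analytic periodic functions. They showed
that the minimal error behaves like $\exp(-c\,n^{1/B(s)})$, where the exponent
$1/B(s)$ is the same for the class $\Lambda^{\rm all}$ of all linear functionals
and the class $\Lambda^{\rm std}$ of function values. Their regular grids attain
this exponent but in general not the best constant $c$. They may need $s!$ times
too many points.

Much more is now known about function values, see the survey~\cite{KU26}. Under
mild assumptions, suitably selected points are as good as linear functionals up to
a constant factor in their number~\cite{DKU,KSUW}. The factor can be brought close
to one if the points are selected one after another for the given
space~\cite{CD,CDKU}, or if a determinant is maximized, see~\cite{NU} for a recent
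result of this kind. The general theorems for \emph{independent} points need a
logarithmic factor~\cite{BG,CM,KU21}. For arbitrary spaces this factor cannot be
removed, as piecewise constant functions show. For analytic functions it leads to
the bound $\exp(-c\,(n/\log n)^{1/B(s)})$.

The same question has a classical form for polynomial interpolation on a compact
set $K$. In one variable, the theorems of Fej\'er, Kalm\'ar and Walsh say that
interpolation converges at the best geometric rate iff the nodes are asymptotically
distributed according to the equilibrium measure of $K$, see~\cite{Walsh}. In
several variables, this distribution is necessary for subexponential Lebesgue
constants. This follows from the theorem of Berman, Boucksom and Witt
Nystr\"om~\cite{BBW}, see~\cite{BBCL}. It is not sufficient, since well distributed
nodes may lie on a hypersurface of degree $k$. Fekete points are good nodes, but
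they solve a hard optimization problem and are not nested. Finding good nodes on
sets such as the ball or the simplex is a long-standing problem, discussed
in~\cite{BBCL}. Random nodes are known to be unisolvent~\cite{DSV}, but this says
nothing about convergence.

We prove that independent points solve both problems. In the Korobov spaces,
uniform points attain the best constant $c$. On a H\"older regular compact set $K$,
almost every sequence drawn from the equilibrium measure has Lebesgue constants
$L_k$ with
$$
\lim_{k\to\infty}L_k^{1/k}=1 .
$$
For a distribution with potential $\varphi$ and support $D\subseteq K$, the limit is
$\exp(\max_K\varphi-\min_D\varphi)$. To our knowledge these results are new for
$s\ge2$. For such general $K$ we also know of no earlier proof that a nested
sequence of nodes with $L_k^{1/k}\to1$ exists.

The proof has three steps. First, independent points have an almost maximal
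Vandermonde determinant. Second, if one polynomial is exponentially small at all
points, then so are its products with polynomials of low degree, and there are too
many of those for a large determinant. This settles the case of slight
oversampling. Third, we remove the oversampling. The first step is related to
Berman's large deviation theorem for Gibbs measures~\cite{Berman}, which also
regularizes the logarithm of the determinant in all variables at once. The third
step borrows from Rudelson and Vershynin~\cite{RV} the distinction between sparse
and spread-out null vectors of a random matrix.

Sections~\ref{secKor} and~\ref{secInt} introduce the two problems, and
Section~\ref{secmain} states the results. Section~\ref{secprel} contains the tools
common to both. Theorem~\ref{thmKor} is proved in Section~\ref{secproofKor}.
Theorem~\ref{thmInt} is proved in Section~\ref{secproofInt}, using three lemmas from
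Section~\ref{secprelInt}. Section~\ref{secdet} concerns deterministic points.

\section{The Korobov space and $L_2$-approximation}\label{secKor}

The dimension $s$ is fixed throughout. Let $\omega\in(0,1)$, let $\bsa=\{a_j\}$ and
$\bsb=\{b_j\}$ satisfy $a_j,b_j\ge1$, and put
$$
\varrho(\bsy)=\sum_{j=1}^sa_j|y_j|^{b_j},\qquad B(s)=\sum_{j=1}^s\frac1{b_j}.
$$
The Korobov space $H$ of~\cite{DKPW} consists of the one-periodic functions with
$$
\|f\|_H^2=\sum_{\bsh\in\ZZ^s}|\widehat f(\bsh)|^2\,\omega^{-\varrho(\bsh)}<\infty .
$$
The error of an algorithm is its largest error in $L_2([0,1]^s)$ over the unit ball
of $H$. We write $e^{\rm all}(n,s)$ for the minimal error achievable with $n$ linear
functionals, and $e(\bsx_1,\dots,\bsx_n)$ for the minimal error achievable with the
values at the given points. The smallest $n$ for which these errors are at most $\e$
are denoted by $n^{\rm all}(\e,s)$ and, for a sequence of random points, by
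$n^{\rm iid}(\e,s)$.

Let $\cA(t)=\{\bsh\in\ZZ^s:\varrho(\bsh)<t\}$. The set $\{\varrho\le t\}$ is the image
of $\{\varrho\le1\}$ under $T_t=\operatorname{diag}(t^{1/b_j})$. Hence
$|\cA(t)|\sim v_s\,t^{B(s)}$ as $t\to\infty$, where
$$
v_s=\operatorname{vol}\{\varrho\le1\}
=\frac1{\Gamma(1+B(s))}\prod_{j=1}^s2\,a_j^{-1/b_j}\,\Gamma(1+1/b_j).
$$
By \cite[Section~5]{DKPW} we have
$n^{\rm all}(\e,s)=|\cA(\log\e^{-2}/\log\omega^{-1})|$, and therefore
\begin{equation}\label{eall}
\log\frac1{e^{\rm all}(n,s)}\sim\frac{\log\omega^{-1}}2
\left(\frac n{v_s}\right)^{1/B(s)}\qquad\mbox{as}\quad n\to\infty .
\end{equation}

\section{Polynomial interpolation}\label{secInt}

Let $\cP_k$ be the space of complex polynomials of total degree at most $k$ in $s$
variables, and let $N_k=\binom{k+s}s$ be its dimension. We use the language of
pluripotential theory, see~\cite{GZ}. The Lelong class $\cL$ consists of the
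plurisubharmonic functions $u\not\equiv-\infty$ on $\CC^s$ with
$u(\bsz)\le\log(1+|\bsz|)+\mathcal{O}(1)$. It contains $k^{-1}\log|p|$ for every
nonzero $p\in\cP_k$.

We call $\varphi\in\cL$ a \emph{potential} if $\varphi-\frac12\log(1+|\bsz|^2)$
extends to a H\"older continuous function on projective space. Its Monge--Amp\`ere
measure $\MA(\varphi)=({\rm dd}^c\varphi)^s$ is normalized to have mass one. A
probability measure $\mu$ is \emph{admissible} if it has compact support
$D\subset\CC^s$ and $\mu=\MA(\varphi)$ for a potential $\varphi$. We then put
$$
\|p\|_k=\max_D|p|\,\de^{-k\varphi}\qquad\mbox{for}\quad p\in\cP_k .
$$

The extremal function of a compact set $K\subset\CC^s$ is
$V_K=\sup\{u\in\cL:u\le0\mbox{ on }K\}$. We say that $K$ is \emph{H\"older regular}
if $V_K$ is H\"older continuous. This holds for the torus
$\TT^s=\{|z_1|=\dots=|z_s|=1\}$, for convex bodies in $\RR^s$, and for compact
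subanalytic subsets of $\RR^s$ that are the closure of their interior~\cite{PP}.

For such $K$ the function $V_K$ is a potential. Indeed, let $\widetilde V$ be the
plurisubharmonic extension of $V_K(\bsz/z_0)+\log|z_0|$ to $\CC^{s+1}$, and let $U$
be a unitary matrix near the identity. Then $\widetilde V(U(1,\cdot))$ belongs to
$\cL$ and is at most $C\|U-I\|^\alpha$ on $K$. Hence
$\widetilde V\circ U\le\widetilde V+C\|U-I\|^\alpha$, which is the required H\"older
estimate.

Thus the \emph{equilibrium measure} $\mu_K=\MA(V_K)$ is admissible. It is supported
in $K$, and for $\varphi=V_K$ we have $\|p\|_k=\max_K|p|$. For $\TT^s$ it is the
uniform distribution. For $[-1,1]^s$, the real unit ball and the real unit simplex
its density is proportional to
$$
\prod_{j}(1-x_j^2)^{-1/2},\qquad (1-|\bsx|^2)^{-1/2},\qquad
\Big(x_1\cdots x_s\big(1-\textstyle\sum_jx_j\big)\Big)^{-1/2},
$$
respectively, see~\cite{Baran}. A probability measure with a bounded density with
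respect to an admissible measure is again admissible~\cite{DDGKPZ}. This covers the
uniform distribution on a real convex body.

Suppose that $\bsx_1,\dots,\bsx_{N_k}\in K$ are unisolvent for $\cP_k$, and let
$\ell_{k,j}$ be their Lagrange polynomials. The interpolation operator and its
Lebesgue constant are
$$
I_kf=\sum_{j=1}^{N_k}f(\bsx_j)\,\ell_{k,j},\qquad
L_k=\max_K\sum_{j=1}^{N_k}|\ell_{k,j}| .
$$
For $R>1$, let $F_R$ be the class of holomorphic functions on $\{V_K<\log R\}$ that
are bounded by one. Let $e(I_k,R)$ be the worst-case error of $I_k$ over $F_R$ in
the maximum norm on $K$. Let $e^{\rm all}(n,R)$ be the corresponding minimal error
of algorithms that use $n$ linear functionals.

\section{The main results}\label{secmain}

\begin{theorem}\label{thmKor}
Let $s$, $\bsa$, $\bsb$ and $\omega$ be as in Section~\ref{secKor}, and let
$\bsx_1,\bsx_2,\dots$ be independent and uniformly distributed in $[0,1]^s$. Then,
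almost surely,
$$
\lim_{n\to\infty}\frac{\log e(\bsx_1,\dots,\bsx_n)}{\log e^{\rm all}(n,s)}=1
\qquad\mbox{and}\qquad
\lim_{\e\to0}\frac{n^{\rm iid}(\e,s)}{n^{\rm all}(\e,s)}=1 .
$$
This remains true if the error for the random points is measured in $L_\infty$.
\end{theorem}

\begin{theorem}\label{thmInt}
Let $K\subset\CC^s$ be H\"older regular, and let $\mu$ be an admissible measure with
potential $\varphi$ and support $D\subseteq K$. Let $\bsx_1,\bsx_2,\dots$ be
independent with distribution $\mu$. The following statements hold almost surely.
\begin{enumerate}
\item\label{P1} For all $\delta,\eta>0$ and all sufficiently large $k$,
\begin{equation}\label{norming}
\|p\|_k\le\de^{\eta k}\max_{i\le(1+\delta)N_k}|p(\bsx_i)|\,\de^{-k\varphi(\bsx_i)}
\qquad\mbox{for all}\quad p\in\cP_k .
\end{equation}
\item\label{P2} The first $N_k$ points are unisolvent for $\cP_k$ for every $k$, and
$$
u_{k,j}:=\frac1k\log\frac{|\ell_{k,j}|}{\|\ell_{k,j}\|_k}\ \longrightarrow\ \varphi
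$$
in $L_1^{\rm loc}(\CC^s)$ as $k\to\infty$, uniformly in $j\le N_k$.
\item\label{P3} We have
$$
\lim_{k\to\infty}L_k^{1/k}=\exp\Big(\max_K\varphi-\min_D\varphi\Big).
$$
This limit equals one iff $\mu=\mu_K$.
\item\label{P4} If $\mu=\mu_K$ then, for every $R>1$,
$$
\lim_{k\to\infty}e(I_k,R)^{1/k}=\lim_{k\to\infty}e^{\rm all}(N_k,R)^{1/k}=\frac1R .
$$
\end{enumerate}
\end{theorem}

We add some comments. The distribution in Theorem~\ref{thmKor} does not depend on
$\bsa$, $\bsb$ or $\omega$, and the algorithm in the proof is plain least squares.
For comparison, a regular grid with $m_j$ points in direction $j$ cannot tell the
frequencies $\lceil m_j/2\rceil$ and $-\lfloor m_j/2\rfloor$ apart. So every
algorithm on such a grid needs asymptotically at least
$\Gamma(1+B(s))/\prod_j\Gamma(1+1/b_j)$ times $n^{\rm all}(\e,s)$ points. This factor
is $s!$ if all $b_j=1$.

Point~\ref{P1} of Theorem~\ref{thmInt} concerns least squares. For $\mu=\mu_K$ it
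shows that any oversampling factor larger than one gives a least squares projection
of norm $\de^{o(k)}$ on $C(K)$.

Point~\ref{P2} says that the polynomial of degree $k$ through $N_k-1$ random points
solves the equation $\MA(\varphi)=\mu$ in the limit. For $s=1$ this is the law of
large numbers for $k^{-1}\sum_i\log|z-x_i|$. For $s\ge2$ there is no such product
formula.

Point~\ref{P3} is the central result. For $\mu\ne\mu_K$ it quantifies the Runge
phenomenon in several variables. For the uniform distribution on $[-1,1]$ the limit
is $2$, as for equidistant nodes.

Point~\ref{P4} is the non-periodic counterpart of Theorem~\ref{thmKor}. The same
sequence of points and the same operators $I_k$ are optimal for all $R$.

\section{Preliminaries for both theorems}\label{secprel}

In this section $\mu$ is admissible with potential $\varphi$ and support $D$, and
$\bsx_1,\bsx_2,\dots$ are independent with distribution $\mu$. The letters $C$ and
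$c$ denote positive constants that do not depend on $k$ or $n$.

\subsection{Known results}

We give $\cL$ the topology of the $L_1$ norm $\|\cdot\|$ with weight
$g(\bsz)=(1+|\bsz|^2)^{-s-1}$. The set
$$
\cL_\varphi=\{u\in\cL:\ \max_D(u-\varphi)=0\}
$$
is compact, and every $u\in\cL$ differs from an element of $\cL_\varphi$ by a
constant. If $u_j\to u$ in $\cL$, then Hartogs' lemma gives
$\limsup_j\max_U(u_j-\varphi)\le\max_U(u-\varphi)$ for compact $U$.
See~\cite{GZ} for these standard facts. We also use the following theorems.

\begin{itemize}
\item[(F1)] If $u\in\cL$ and $u\le\varphi$ on $D$, then $u\le\varphi$ on $\CC^s$
\cite[Lemma~6.5]{BT}. In particular $|p|\le\|p\|_k\,\de^{k\varphi}$ on $\CC^s$ for
$p\in\cP_k$. Conversely, for $\eta>0$, all large $k$ and every $\bsx\in D$, there is
$P\in\cP_k$ with $\|P\|_k\le1$ and $|P(\bsx)|\ge\de^{k(\varphi(\bsx)-\eta)}$. This is
Siciak's theorem~\cite{Siciak}. Uniformity in $\bsx$ follows by compactness and by
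taking powers.
\item[(F2)] For every compact subset of $\cL$ there are $\alpha\in(0,1]$ and $C$ such
that
$$
\int\de^{-\alpha u}\rd\mu\le C\qquad\mbox{and}\qquad
\Big|\int(u-v)\rd\mu\Big|\le C\,\|u-v\|^\alpha
$$
for all $u,v$ in this subset~\cite{DNS,DN}.
\item[(F3)] Let $\Delta$ be the Vandermonde determinant of $\cP_k$. The empirical
measures of the points that maximize
$|\Delta(\bsz_1,\dots,\bsz_{N_k})|\,\de^{-k\sum_i\varphi(\bsz_i)}$ over $D^{N_k}$
converge weakly to $\mu$. This is the theorem on weighted Fekete points
of~\cite{BBW}. The weighted extremal function of $D$ is $\varphi$ by (F1).
\item[(F4)] Let $\nu$ be the uniform distribution on a ball in $\CC^s$. Then
$(1-t)\mu+t\nu$ is admissible for $t\in[0,1]$, by the convexity theorem
of~\cite{DDGKPZ}. It has potentials $\varphi_t$ with
$\sup_{\CC^s}|\varphi_t-\varphi|\to0$ as $t\to0$. This is Ko{\l}odziej's stability
theorem~\cite{Kol}, in the form~\cite{DZ} for densities with respect to a measure
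dominated by capacity. It applies since $\mu+\nu$ is dominated by every power of the
capacity~\cite{DNS,DDGKPZ}.
\end{itemize}

By (F1) and (F2) we have $\int\de^{-\alpha u}\rd\mu\le C_0\,\de^{-\alpha u(\bsw)}$ for
all $u\in\cL$ and $\bsw\in\TT^s$. Let $F$ be a polynomial in $n$ variables from
$\CC^s$ that has degree at most $k$ in each of them. Integrating one variable at a
time gives
\begin{equation}\label{negmom}
\int|F|^{-\alpha/k}\rd\mu^n\le C_0^{\,n}\,
\Big(\max_{(\TT^s)^n}|F|\Big)^{-\alpha/k}.
\end{equation}
In particular, if $F\not\equiv0$, then $\log|F|$ is integrable and
$F(\bsx_1,\dots,\bsx_n)\ne0$ almost surely.

We write $\nu_Z$ for the empirical measure of a tuple $Z$, and $W$ for the
Kantorovich distance of probability measures on $D$. For two $n$-tuples,
$nW(\nu_Z,\nu_{Z'})$ is the least total length of a matching between them. For
$X=(\bsx_1,\dots,\bsx_n)$ we have
\begin{equation}\label{wass}
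W(\nu_X,\mu)=\mathcal{O}\big(n^{-1/(2s+2)}\big)\qquad
\mbox{in expectation and almost surely.}
\end{equation}
Indeed, a partition of $D$ into $\mathcal{O}(t^{-2s})$ sets of diameter at most $t$
bounds the expectation by $t+Ct^{-s}n^{-1/2}$. Take $t=n^{-1/(2s+2)}$. By the bounded
differences inequality, a deviation of $n^{-1/4}$ has probability at most
$\de^{-c\sqrt n}$.

\subsection{Two lemmas}

For $u\in\cL$ and $r>0$, let $u^r(\bsz)=\max_{|\bsw-\bsz|\le r}u(\bsw)$.

\begin{lemma}\label{lemsup}
For every $u\in\cL$, the value $u^r(\bsz)$ is a convex nondecreasing function of
$\log r$, and $u^r$ is Lipschitz continuous with constant $1/r$. Moreover, there are
$\beta\in(0,1]$ and $C$ such that
$$
\int(u^r-u)\rd\mu\le C\,r^\beta\qquad\mbox{for all}\quad u\in\cL,\ r\in(0,1].
$$
\end{lemma}

\begin{proof}
Convexity is the three circles theorem, and the growth of $u$ shows that the slope
is at most one. Hence
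$u^r(\bsz')\le u^{r+|\bsz-\bsz'|}(\bsz)\le u^r(\bsz)+|\bsz-\bsz'|/r$.

For the last claim we may assume that $u\in\cL_\varphi$. Let $t\in(0,1]$ and
$v=u*\chi_t\ge u$, where $\chi_t$ is a standard radial mollifier supported in the
ball of radius $t$. These functions $v$ lie in a compact subset of $\cL$. Since
$|\nabla g|\le Cg$, we have $\|v-u\|=\int u\,(g*\chi_t-g)\le Ct$. So
$\int(v-u)\rd\mu\le Ct^\alpha$ by (F2). Within distance one of $D$ we have
$|\nabla v|\le Ct^{-2s-1}$. Thus $u^r\le v+Crt^{-2s-1}$ on $D$, and we take
$t=r^{1/(2s+2)}$.
\end{proof}

\begin{lemma}\label{lemprod}
For every $\eta>0$ there is $\gamma_0\in(0,1)$ such that
$$
\|pq\|_{k+l}\ge\de^{-\eta k}\,\|p\|_k\,\|q\|_l\qquad
\mbox{for all}\quad p\in\cP_k,\ q\in\cP_l,\ 1\le l\le\gamma_0k .
$$
\end{lemma}

\begin{proof}
Let $\|p\|_k=\|q\|_l=1$. Choose $r$ such that $\varphi^r\le\varphi+\eta/4$ on $D$.
Take $\bsz\in D$ with $|p(\bsz)|=\de^{k\varphi(\bsz)}$, and average over the ball
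with center $\bsz$ and radius $r$. The mean of $\log|p|$ is at least
$k\varphi(\bsz)$. The mean of $\log|q|$ is at least $l(\varphi(\bsz)-C_r)$, because
$l^{-1}\log|q|$ lies in the compact set $\cL_\varphi$. By (F1), the mean of
$\log|pq|$ is at most $\log\|pq\|_{k+l}+(k+l)(\varphi(\bsz)+\eta/4)$. Hence
$\log\|pq\|_{k+l}\ge-\eta k/2-lC_r$, and any $\gamma_0\le\eta/(2C_r)$ will do.
\end{proof}

\subsection{Determinants at independent points}

Let $k$ run through an infinite set of integers. Let $\Pi_k\subseteq\cP_k$ be
subspaces of dimension $n=n_k\to\infty$ with bases $p_1,\dots,p_n$. For
$Z=(\bsz_1,\dots,\bsz_n)$ put
$$
\Delta(Z)=\det(p_j(\bsz_i)),\qquad \Phi(Z)=\frac1k\log|\Delta(Z)|,\qquad
\Phi_r(Z)=\max_{|\bsw_i-\bsz_i|\le r}\Phi(\bsw_1,\dots,\bsw_n).
$$
We pass from $\Phi$ to $\Phi_r$ by maximizing over one variable at a time. Each
intermediate function belongs to $\cL$, or is identically $-\infty$, in each variable
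separately. So Lemma~\ref{lemsup} gives, for $X=(\bsx_1,\dots,\bsx_n)$,
\begin{equation}\label{telescope}
\EE\big(\Phi_r(X)-\Phi(X)\big)\le C\,n\,r^\beta .
\end{equation}

The next proposition says that independent points have the largest determinant that
their limit distribution allows.

\begin{proposition}\label{propdet}
Let $Y=Y_k\in D^n$ satisfy $\Delta(Y)\ne0$ and $W(\nu_Y,\mu)\to0$. Then for every
$\eta>0$ there is $c>0$ such that, for large $k$,
$$
|\Delta(X)|\ge\de^{-\eta kn}\,|\Delta(Y)|\qquad
\mbox{with probability at least }1-\de^{-cn}.
$$
\end{proposition}

\begin{proof}
The function $\Phi_r$ is symmetric. By Lemma~\ref{lemsup} it is Lipschitz continuous
with constant $1/r$ in each variable. Matching $X$ with $Y$ gives
$$
\Phi_r(X)\ge\Phi_r(Y)-\frac nr\,W(\nu_X,\nu_Y)\ge\Phi(Y)-\frac nr\,W(\nu_X,\nu_Y).
$$
Fix $r$ with $Cr^\beta\le\eta/4$. By \eqref{wass} and \eqref{telescope} we get
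$\EE\,\Phi(X)\ge\Phi(Y)-\eta n/2$ for large $k$.

It remains to prove concentration. The $j$th difference of the martingale
$\EE(\Phi(X)\mid\bsx_1,\dots,\bsx_j)$ is $\xi_j=u(\bsx_j)-\int u\rd\mu$, where
$$
u(\bsz)=\int\Phi(\bsx_1,\dots,\bsx_{j-1},\bsz,\cdot)\rd\mu^{n-j}.
$$
Almost surely $u\in\cL$. After subtracting a constant we have $u\in\cL_\varphi$. Then
$u\le\max_D\varphi$ on $D$, and (F2) bounds the conditional expectation of
$\de^{\alpha|\xi_j|}$ by a constant. Since $\xi_j$ has conditional mean zero, the
conditional expectation of $\de^{-\lambda\xi_j}$ is at most $\de^{C\lambda^2}$ for
$0\le\lambda\le\alpha/2$. So the event $\sum_j\xi_j\le-\eta n/2$ has probability at
most $\exp(n(C\lambda^2-\lambda\eta/2))$. A small $\lambda$ completes the proof.
\end{proof}

Put $\cD(Z)=|\Delta(Z)|\,\de^{-k\sum_i\varphi(\bsz_i)}$. We say that the spaces
$\Pi_k$ are \emph{adapted} to $\mu$ if there are $Y\in D^n$ with
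$$
W(\nu_Y,\mu)\to0\qquad\mbox{and}\qquad \cD(Y)\ge\de^{-o(kn)}\max_{D^n}\cD .
$$
By (F3) the spaces $\cP_k$ are adapted to $\mu$.

\begin{proposition}\label{propsub}
Let the spaces $\Pi_k$ be adapted to $\mu$, and let $\eta,\theta>0$. There is $c>0$
such that the following holds for large $k$ with probability at least
$1-\de^{-cn}$. There is no subspace $S\subseteq\Pi_k$ with $\dim S\ge\theta n$ and
$$
\max_{i\le n}|p(\bsx_i)|\,\de^{-k\varphi(\bsx_i)}\le\de^{-\eta k}\,\|p\|_k
\qquad\mbox{for all}\quad p\in S.
$$
\end{proposition}

\begin{proof}
We apply Proposition~\ref{propdet} to $\Delta(X)$ and Hoeffding's inequality to
$\sum_i\varphi(\bsx_i)$. With the stated probability we obtain
\begin{equation}\label{largedet}
\cD(X)\ge\de^{-\eta\theta kn/2}\max_{D^n}\cD .
\end{equation}
Let $\cD$ attain its maximum at $(\bsz_1,\dots,\bsz_n)$, and define $q_j\in\Pi_k$ by
$q_j(\bsz_i)\,\de^{-k\varphi(\bsz_i)}=\delta_{ij}$. Cramer's rule gives
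$\|q_j\|_k\le1$. So the matrix $M=(q_j(\bsx_i)\,\de^{-k\varphi(\bsx_i)})$ has spectral
norm at most $n$, and $|\det M|=\cD(X)/\max\cD$.

Suppose that $S$ exists. For $p=\sum_jc_jq_j\in S$ with coefficient vector
$\boldsymbol c$ we have
$$
|M\boldsymbol c|\le\sqrt n\,\de^{-\eta k}\|p\|_k\le n\,\de^{-\eta k}|\boldsymbol c| .
$$
Hence at least $\theta n$ singular values of $M$ are at most $n\,\de^{-\eta k}$, and
$|\det M|\le n^n\de^{-\eta\theta kn}$. Since $\log n\le s\log(k+1)$, this contradicts
\eqref{largedet} for large $k$.
\end{proof}

\section{The proof of Theorem~\ref{thmKor}}\label{secproofKor}

We identify $[0,1)^s$ with $\TT^s$. The uniform distribution $\mu$ is admissible with
$\varphi=\max_j\log^+|z_j|$, which vanishes on $D=\TT^s$. So every norm $\|\cdot\|_k$
is the maximum norm $\|\cdot\|_\infty$ on the torus. Let $\cT(t)$ be the space of
trigonometric polynomials with frequencies in $\cA(t)$. These frequencies satisfy
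$|h_j|<t$ for $t\ge1$. Hence multiplication by $(z_1\cdots z_s)^{\lceil t\rceil}$
maps $\cT(t)$ into $\cP_{2s\lceil t\rceil}$ and preserves absolute values on $\TT^s$.

Fix $\kappa\in(0,1)$ and $\eta>0$. For integers $m\ge1$ put
$$
k=4sm,\qquad \Pi_k=(z_1\cdots z_s)^{2m}\,\cT((1+\kappa)m)\subseteq\cP_k,\qquad
n=n(m)=|\cA((1+\kappa)m)| .
$$

We first show that these spaces are adapted to $\mu$. For the monomial basis,
$|\Delta|^2/n!$ is a probability density with respect to $\mu^n$. It defines a
determinantal point process whose kernel $G$ satisfies $G(\bsz,\bsz)=n$. Let $Y$ be
drawn from it, and let $\psi$ be real and continuous. Then $\sum_i\psi(\bsy_i)$ has
mean $n\int\psi\rd\mu$ and variance
$$
n\int\psi^2\rd\mu-\iint\psi(\bsz)\psi(\bsw)\,|G(\bsz,\bsw)|^2\rd\mu(\bsz)\rd\mu(\bsw)
\le n\int\psi^2\rd\mu ,
$$
because $|G|^2$ is positive semidefinite. Hence $W(\nu_Y,\mu)\to0$ in probability.
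Also $|\Delta(Y)|^2\ge n!/2$ with probability at least $1/2$, whereas
$|\Delta|^2\le n^n\le\de^nn!$ on $D^n$ by Hadamard's inequality. So suitable tuples
$Y$ exist.

We claim that almost surely, for all large $m$,
\begin{equation}\label{trignorming}
\|p\|_\infty\le\de^{\eta m}\max_{i\le n(m)}|p(\bsx_i)|\qquad
\mbox{for all}\quad p\in\cT(m).
\end{equation}
For small $\gamma>0$, the sum of the sets $\{\varrho\le1\}$ and
$\{\varrho\le\gamma\}$ lies in $\{\varrho<1+\kappa\}$. Applying $T_m$ gives
$\cA(m)+\cA(\gamma m)\subseteq\cA((1+\kappa)m)$. If $\gamma$ is small enough and $m$
is large, Lemma~\ref{lemprod} also gives
$$
\|pq\|_\infty\ge\de^{-\eta m/2}\,\|p\|_\infty\|q\|_\infty\qquad
\mbox{for}\quad p\in\cT(m),\ q\in\cT(\gamma m).
$$
Suppose that $p$ violates \eqref{trignorming}. Then every element of
$p\,\cT(\gamma m)\subseteq\cT((1+\kappa)m)$ is at most $\de^{-\eta m/2}$ times its
norm at all $n(m)$ points. This space has dimension $|\cA(\gamma m)|\ge\theta\,n(m)$
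for a fixed $\theta>0$. By Proposition~\ref{propsub}, this happens with probability
at most $\de^{-c\,n(m)}$. The Borel--Cantelli lemma proves the claim.

Let $S_m$ be the least squares projection onto $\cT(m)$ for the first $n(m)$ points.
By \eqref{trignorming} its norm on continuous functions is at most
$\sqrt{n(m)}\,\de^{\eta m}$. For $\|f\|_H\le1$, the Cauchy--Schwarz inequality bounds
the uniform distance from $f$ to $\cT(m)$ by
$$
\Big(\sum_{\varrho(\bsh)\ge m}\omega^{\varrho(\bsh)}\Big)^{1/2}
\le\omega^{(1-\kappa)m/2}\Big(\sum_{\bsh\in\ZZ^s}\omega^{\kappa\varrho(\bsh)}\Big)^{1/2}.
$$
Hence $\|f-S_mf\|_\infty\le C\sqrt{n(m)}\,\de^{\eta m}\,\omega^{(1-\kappa)m/2}$.

Given $n$ points, take the largest $m$ with $n(m)\le n$. Then
$m\sim(n/v_s)^{1/B(s)}/(1+\kappa)$, and almost surely
$$
\liminf_{n\to\infty}\frac{-\log e(\bsx_1,\dots,\bsx_n)}{(n/v_s)^{1/B(s)}}
\ge\frac{\frac12(1-\kappa)\log\omega^{-1}-\eta}{1+\kappa}.
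$$
Let $\kappa$ and $\eta$ tend to zero along a sequence. Since
$e(\bsx_1,\dots,\bsx_n)\ge e^{\rm all}(n,s)$, the first limit in
Theorem~\ref{thmKor} follows from \eqref{eall}. The second follows by inverting the
two asymptotic relations. The upper bound was proved in $L_\infty$, so it covers both
norms. \qed

\section{Preliminaries for interpolation}\label{secprelInt}

We keep the assumptions of Section~\ref{secprel} and take $\Pi_k=\cP_k$. We write
$N=N_k$ and $\ell_j=\ell_{k,j}$. The Lagrange polynomials exist almost surely by
\eqref{negmom}.

The first lemma says that no $u\in\cL$ can be much smaller than its mean on tiny
balls around the sample points, even if $u$ depends on these points.

\begin{lemma}\label{lemflat}
Let $A\ge1$ and $\rho=N^{-A}$. Almost surely,
$$
\limsup_{k\to\infty}\ \sup_{u\in\cL}
\Big(\int u\rd\mu-\frac1N\sum_{i=1}^Nu^\rho(\bsx_i)\Big)\le0 .
$$
\end{lemma}

\begin{proof}
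Let $r=N^{-1/(4s+4)}$ and $Q=8(s+1)A$. Then $\log(r/\rho)\le Q\log(\sqrt r/r)$, and
the convexity in Lemma~\ref{lemsup} gives
$$
u^\rho\ge\psi:=u^r-Q\big(u^{\sqrt r}-u^r\big).
$$
By the same lemma, $\psi$ has Lipschitz constant $(2Q+1)/r$ and
$\int\psi\rd\mu\ge\int u\rd\mu-CQr^{\beta/2}$. So the supremum is at most
$CQr^{\beta/2}+(2Q+1)W(\nu_X,\mu)/r$. This tends to zero by \eqref{wass}.
\end{proof}

The second lemma compares two Lagrange polynomials near each other's nodes.

\begin{lemma}\label{lempair}
Let $\rho=N^{-4/\beta}$. Almost surely, for all large $k$ and all $i\ne j$,
$$
\max_{|\bsz-\bsx_i|\le\rho}|\ell_j(\bsz)|\ \cdot
\max_{|\bsw-\bsx_j|\le\rho}|\ell_i(\bsw)|\le\de+\de^2 .
$$
\end{lemma}

\begin{proof}
By \eqref{telescope} and Markov's inequality, the event $\Phi_\rho(X)>\Phi(X)+1/k$
has probability at most $CkN^{-3}\le Ck^{-2}$. So almost surely, for large $k$,
moving each point by at most $\rho$ multiplies $|\Delta(X)|$ by at most $\de$.
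Moving only $\bsx_i$ to $\bsz$ multiplies $\Delta(X)$ by $\ell_i(\bsz)$. Moving only
$\bsx_j$ to $\bsw$ multiplies it by $\ell_j(\bsw)$. Moving both multiplies it by
$\ell_i(\bsz)\ell_j(\bsw)-\ell_j(\bsz)\ell_i(\bsw)$. All three factors have modulus at
most $\de$, and the claim follows.
\end{proof}

The third lemma says that an approximate linear relation between the evaluations at
the sample points must involve a fixed proportion of them.

\begin{lemma}\label{lemspread}
For all $\eta,\gamma>0$ there is $\theta>0$ such that the following holds almost
surely for all large $k$. Suppose that $\bsz\in D$ and $c_0,\dots,c_N\in\CC$ satisfy
$$
\sum_{i=1}^Nc_i\,q(\bsx_i)=c_0\,q(\bsz)\quad
\mbox{for all }q\in\cP_{\lfloor\gamma k\rfloor},\qquad
\max_{1\le i\le N}|c_i|=1,\qquad|c_0|\le\de^{-2\eta k}.
$$
Then $|c_i|\ge\de^{-\eta k}$ for at least $\theta N$ indices $i\ge1$.
\end{lemma}

\begin{proof}
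For $m\le N$ let $d_m=\lfloor s\,m^{1/s}\rfloor$. Since
$N_{d_m}\ge(1+d_m/s)^s\ge m$, we can fix distinct monomials $q_1,\dots,q_m$ of degree
at most $d_m$. Let $\Delta_m$ be their Vandermonde determinant. It has a coefficient
equal to one, so its maximum modulus on the torus is at least one. By \eqref{negmom}
and Markov's inequality, a fixed set of $m$ sample points satisfies
$$
|\Delta_m|^{-\alpha/d_m}>C_0^{\,m}\,(\de N/m)^{3m}
$$
with probability at most $(\de N/m)^{-3m}$. There are at most $(\de N/m)^m$ such sets
among the first $N$ points, and $\sum_{m\le N}(\de N/m)^{-2m}=\mathcal{O}(N^{-2})$.
So almost surely, for large $k$, every $m\le N$ and every set of $m$ of these points
satisfy
\begin{equation}\label{allsubsets}
\frac1m\log|\Delta_m|\ge-C\,m^{1/s}\log(\de N/m).
\end{equation}

Now relabel the points so that $1=|c_1|\ge|c_2|\ge\cdots\ge|c_N|$. Put
$\sigma_i=-\log|c_i|$, and let $\bar\sigma_m$ be the mean of
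$\sigma_1,\dots,\sigma_m$. Let $J=\lceil\theta N\rceil$. If $\theta$ is small and $k$
is large, then $J<N$ and $2d_J\le\lfloor\gamma k\rfloor$. For $m\le J$ consider the
$m\times m$ matrix with entries
$$
\sum_{i\le m}c_i\,q_a(\bsx_i)q_b(\bsx_i)
=c_0\,q_a(\bsz)q_b(\bsz)-\sum_{i>m}c_i\,q_a(\bsx_i)q_b(\bsx_i).
$$
By the left-hand side, its determinant is
$c_1\cdots c_m\,\Delta_m(\bsx_1,\dots,\bsx_m)^2$. By the right-hand side, its entries
are at most $2NC^{d_m}\max(\de^{-2\eta k},|c_{m+1}|)$ in modulus. So the modulus of
the determinant is at most the $m$th power of $m$ times this bound. Taking logarithms
and using \eqref{allsubsets}, we get
\begin{equation}\label{recursion}
\min(2\eta k,\sigma_{m+1})\le\bar\sigma_m+\tau_m,\qquad
\tau_m=C\big(m^{1/s}\log(\de N/m)+\log N\big).
\end{equation}
Writing $\log(\de N/m)=\log(\de N/J)+\log(J/m)$, we find that
$$
\max_{m\le J}\tau_m+\sum_{m\le J}\frac{\tau_m}m
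\le C\big(J^{1/s}\log(\de N/J)+\log^2N\big)
\le C\big(\theta^{1/s}\log(\de/\theta)\,k+\log^2N\big).
$$
We fix $\theta$ so small that this is at most $\eta k$ for large $k$.

We show by induction that $\bar\sigma_m\le\sum_{j<m}\tau_j/j$ for $m\le J$. This
holds for $m=1$. If it holds for $m$, then $\bar\sigma_m+\tau_m\le\eta k$. So the
minimum in \eqref{recursion} is $\sigma_{m+1}$, and
$$
\sigma_{m+1}\le\bar\sigma_m+\tau_m\le\eta k,\qquad
\bar\sigma_{m+1}\le\bar\sigma_m+\frac{\tau_m}{m+1}.
$$
This completes the induction and shows that $\sigma_i\le\eta k$ for all $i\le J$.
\end{proof}

\section{The proof of Theorem~\ref{thmInt}}\label{secproofInt}

In each point it is enough to consider countably many values of the small
parameters, so the exceptional null sets can be combined.

\subsection{The proof of Point~\ref{P1}}

We show that \eqref{norming} fails with probability at most $\de^{-cN_k}$ for large
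$k$. The argument applies to every admissible measure.

Take $\gamma_0$ from Lemma~\ref{lemprod} for $\eta/2$. Choose $\gamma\in(0,\gamma_0]$
with $(1+\gamma)^s<1+\delta$, and put $l=\lfloor\gamma k\rfloor$. Then
$N_{k+l}\le(1+\delta)N_k$ for large $k$. Suppose that $p$ violates \eqref{norming}.
For all $q\in\cP_l$ and $i\le N_{k+l}$ we have
$$
|p(\bsx_i)q(\bsx_i)|\,\de^{-(k+l)\varphi(\bsx_i)}
\le\de^{-\eta k}\|p\|_k\|q\|_l\le\de^{-\eta(k+l)/4}\,\|pq\|_{k+l}.
$$
The space $p\,\cP_l$ has dimension $N_l\ge\frac12(\gamma/2)^sN_{k+l}$ for large $k$.
Proposition~\ref{propsub} for $\cP_{k+l}$ gives the bound on the probability, and the
Borel--Cantelli lemma gives Point~\ref{P1}.

\subsection{The proof of Point~\ref{P2}}

Unisolvence follows from \eqref{negmom}. Note that $u_{k,j}\in\cL_\varphi$. Fix
$\eta>0$ and a closed ball $U\subset\CC^s$, and let $\nu$ be the uniform distribution
on $U$. By (F4) there is $t\in(0,1)$ such that $\mu_t=(1-t)\mu+t\nu$ has a potential
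$\varphi_t$ with $|\varphi_t-\varphi|\le\eta$. Choose $\delta>0$ with
$(1+\delta)(1-t)<1$.

We generate independent points with distribution $\mu_t$ by tossing a coin at each
step. With probability $1-t$ we take the next unused point of $\bsx_1,\bsx_2,\dots$,
and otherwise we draw a point from $\nu$. With probability at least
$1-\de^{-cN_k}$ two things happen. The first $\lfloor(1+\delta)N_k\rfloor$ new points
lie in $\{\bsx_1,\dots,\bsx_{N_k-1}\}\cup U$, and they satisfy \eqref{norming} for the
potential $\varphi_t$.

The polynomial $\ell_{k,N_k}$ vanishes at $\bsx_1,\dots,\bsx_{N_k-1}$. So for
$u=u_{k,N_k}$ we obtain from \eqref{norming} and (F1) that
$\sup_{\CC^s}(u-\varphi_t)\le\eta+\max_U(u-\varphi_t)$. It follows that
\begin{equation}\label{rigid}
\max_U(u-\varphi)\ge-3\eta .
\end{equation}
By symmetry the same bound on the probability holds for each $u_{k,j}$, and
$\sum_kN_k\de^{-cN_k}<\infty$. Hence almost surely, for every rational $\eta>0$ and
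every ball $U$ with rational center and radius, \eqref{rigid} holds for all large $k$
and all $u=u_{k,j}$.

Let $u\in\cL_\varphi$ be a limit point of any sequence $u_{k,j_k}$. By (F1) we have
$u\le\varphi$. By Hartogs' lemma, $\max_U(u-\varphi)\ge0$ for all rational balls $U$.
Letting $U$ shrink to a point and using upper semicontinuity, we get $u\ge\varphi$.
So $\varphi$ is the only limit point, and Point~\ref{P2} follows from the compactness
of $\cL_\varphi$.

\subsection{The proof of Point~\ref{P3}}

Put $\lambda_j=\|\ell_j\|_k\,\de^{k\varphi(\bsx_j)}$. By (F1),
\begin{equation}\label{lagrangebound}
|\ell_j(\bsz)|\le\lambda_j\,\de^{k(\varphi(\bsz)-\varphi(\bsx_j))}\qquad
\mbox{for all}\quad\bsz\in\CC^s,
\end{equation}
with equality at some point of $D$. Fix $\eta>0$. We first show that few $\lambda_j$
are large, and then that none is.

Let $\rho=N^{-4/\beta}$. By Point~\ref{P2} and (F2) we have
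$\int(\varphi-u_{k,j})\rd\mu\to0$ uniformly in $j$. Moreover
$N^{-1}\sum_i\varphi^\rho(\bsx_i)\to\int\varphi\rd\mu$. So Lemma~\ref{lemflat} gives
$$
\max_{j\le N}\ \frac1N\sum_{i=1}^N\big(\varphi^\rho-u_{k,j}^\rho\big)(\bsx_i)\to0 .
$$
All terms are nonnegative, and $\varphi^\rho\ge\varphi$. Hence there are numbers
$\kappa_k\to0$ with the following property. For each $j$, all but at most
$\kappa_kN$ indices $i$ satisfy $u_{k,j}^\rho(\bsx_i)\ge\varphi(\bsx_i)-\eta$, that is,
\begin{equation}\label{visible}
\max_{|\bsz-\bsx_i|\le\rho}|\ell_j(\bsz)|
\ge\lambda_j\,\de^{k(\varphi(\bsx_i)-\varphi(\bsx_j)-\eta)}.
\end{equation}

Let $E=\{j:\lambda_j\ge\de^{2\eta k}\}$, and suppose that $|E|>1+2\kappa_kN$. By
counting pairs, there are distinct $i,j\in E$ for which \eqref{visible} holds both as
written and with $i$ and $j$ exchanged. The product of the two right-hand sides is at
least $\de^{2\eta k}$. For large $k$ this contradicts Lemma~\ref{lempair}. Thus
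\begin{equation}\label{few}
|E|=o(N).
\end{equation}

Now choose $\gamma\in(0,1)$ with $2\gamma\max_D|\varphi|\le\eta$, and put
$k'=k-\lfloor\gamma k\rfloor$. Suppose that $k$ is large and
$\lambda_j\ge\de^{6\eta k}$ for some $j$. Take $\bsz\in D$ with equality in
\eqref{lagrangebound}. By (F1) there is $P\in\cP_{k'}$ with $\|P\|_{k'}\le1$ and
$|P(\bsx_j)|\ge\de^{k'\varphi(\bsx_j)-\eta k}$. Define
$$
c_0=P(\bsz)\,\de^{-k'\varphi(\bsz)},\qquad
c_i=\ell_i(\bsz)\,P(\bsx_i)\,\de^{-k'\varphi(\bsz)}\quad\mbox{for}\quad1\le i\le N.
$$
Interpolation reproduces $Pq$ for $q\in\cP_{\lfloor\gamma k\rfloor}$, so
$\sum_ic_i\,q(\bsx_i)=c_0\,q(\bsz)$. By \eqref{lagrangebound} and the choice of
$\gamma$,
$$
|c_0|\le1,\qquad|c_i|\le\lambda_i\,\de^{\eta k},\qquad
|c_j|\ge\lambda_j\,\de^{-2\eta k}\ge\de^{4\eta k}.
$$
We divide by $\max_{i\ge1}|c_i|$ and apply Lemma~\ref{lemspread}. At least $\theta N$
indices satisfy $|c_i|\ge\de^{3\eta k}$, and hence belong to $E$. This contradicts
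\eqref{few}. So $\max_j\lambda_j<\de^{6\eta k}$ for large $k$. Since $\eta$ is
arbitrary, \eqref{lagrangebound} yields
$$
\limsup_{k\to\infty}\frac1k\log L_k\le\max_K\varphi-\min_D\varphi .
$$

We turn to the lower bound. The sample points are dense in $D$, so we can choose
$j_k\le N_k$ with $\varphi(\bsx_{j_k})\to\min_D\varphi$. Write $u_k=u_{k,j_k}$. Since
$\ell_{j_k}(\bsx_{j_k})=1$ and $u_k\le\varphi$, we have
$$
\frac1k\log L_k\ge\max_Ku_k-u_k(\bsx_{j_k})\ge\max_Ku_k-\varphi(\bsx_{j_k}).
$$
By the definition of $V_K$ we have $u_k\le\max_Ku_k+V_K$. Point~\ref{P2} then gives
$\varphi\le\liminf_k\max_Ku_k+V_K$ almost everywhere, and so everywhere by
continuity. As $V_K=0$ on $K$, we get $\liminf_k\max_Ku_k\ge\max_K\varphi$. This
proves the formula for the limit.

If $\mu=\mu_K$, we can take $\varphi=V_K$, and the limit is one. Conversely, suppose
that the limit is one, and normalize $\varphi$ by $\max_K\varphi=0$. Then
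$\varphi\le V_K$ by the definition of $V_K$. Also $\varphi=0=V_K$ on $D$, so
$V_K\le\varphi$ by (F1). Hence $\mu=\mu_K$.

\subsection{The proof of Point~\ref{P4}}

Let $1<R'<R$. Siciak's form of the Bernstein--Walsh theorem~\cite{Siciak} states that
every function $f$ holomorphic on $\{V_K<\log R\}$ satisfies
$\limsup_k\operatorname{dist}(f,\cP_k)^{1/k}\le1/R$, where the distance is taken in
$C(K)$. By the uniform boundedness principle,
$\operatorname{dist}(f,\cP_k)\le C\,(R')^{-k}$ for all $f\in F_R$ and all $k$. Hence
$e(I_k,R)\le C(1+L_k)(R')^{-k}$, and Point~\ref{P3} gives
$\limsup_ke(I_k,R)^{1/k}\le1/R$.

On the other hand, any $N_k$ linear functionals vanish on some $p\in\cP_{k+1}$ with
$\max_K|p|=R^{-k-1}$. The functions $p$ and $-p$ belong to $F_R$ by (F1), and no
algorithm based on these functionals can tell them apart. So
$e(I_k,R)\ge e^{\rm all}(N_k,R)\ge R^{-k-1}$. This completes the proof of
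Theorem~\ref{thmInt}. \qed

\section{Relations to deterministic points}\label{secdet}

Randomness enters the proof of Point~\ref{P1} only through \eqref{largedet}. So for
$\varphi=V_K$, inequality \eqref{norming} holds for every sequence in $K$ whose first
$N_k$ points have a Vandermonde determinant within a factor $\de^{o(kN_k)}$ of the
maximum. Multivariate Leja sequences have this property, see~\cite{BBCL}. Hence least
squares on $\lfloor(1+\delta)N_k\rfloor$ Leja points converges at the best geometric
rate for every $\delta>0$. Our proof of Point~\ref{P3} uses independence in an
essential way, and it does not decide whether interpolation at Leja points has
subexponential Lebesgue constants.

All our results are asymptotic for fixed $s$. We have not estimated the factors
$\de^{o(k)}$ or their dependence on $s$, so no tractability statement follows. It
remains open whether the Lebesgue constants of independent points from $\mu_K$ grow
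only polynomially for $s\ge2$.

\end{document}
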